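\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\msA}{\mathsf{A}}
\newcommand{\msC}{\mathsf{C}}
\newcommand{\msF}{\mathsf{F}}
\newcommand{\msI}{\mathsf{I}}
\newcommand{\msJ}{\mathsf{J}}
\newcommand{\msL}{\mathsf{L}}
\newcommand{\msR}{\mathsf{R}}
\newcommand{\msV}{\mathsf{V}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
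\newcommand{\chr}{\operatorname{char}}

\title[Nil algebras and matrix invariants]{Nil algebras and matrix invariants\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an infinite field of characteristic $p>0$, let $N(n,d)$ be the
nilpotency index of the free $d$-generator algebra with the identity
$x^n=0$, and let $\beta(n,d)$ be the degree needed to generate the
invariants of $d$ matrices of size $n$, where $d\ge2$. We prove that
for each fixed $p$ both numbers are of order $dn^3$, up to a factor
$\log n$. The exponent of $n$ was previously known to lie between $2$
and $4$. For $p>n$, the range of the Nagata--Higman theorem, we prove
that both numbers are at most $2n^2$ for all $d$. This replaces
Higman's bound $2^n-1$ by one of the correct order. Its proof uses
walled diagrams in which closed loops vanish, together with an odd
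element of square one that slides between strands.
\end{abstract}

\maketitle

\section*{Introduction}

{\it Schur--Weyl duality} converts identities between matrices into
relations between diagrams. One of its classical applications links
two numbers that come from different parts of algebra. The first,
$N_K(n,d)$, is the least $N$ such that all products of $N$ elements
vanish in every associative $K$-algebra with $d$ generators that
satisfies the identity $x^n=0$. The second, $\beta_K(n,d)$, is the
least $b$ such that the ring of conjugation invariants of $d$ matrices
of size $n$ is generated in degrees at most $b$. We assume throughout
that $n,d\ge2$.

In characteristic zero the growth of these numbers is understood. The
{\it Nagata--Higman theorem} \cite{DI,Na,Hi} gives
$N_K(n,d)\le 2^n-1$. Razmyslov \cite{Ra} and Procesi \cite{Pr} related
$N_K$ to $\beta_K$, Razmyslov proved that $N_K(n,d)\le n^2$, and Kuzmin
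\cite{Ku} proved that $N_K(n,d)\ge n(n+1)/2$. See \cite{Fo} for an
exposition and \cite{Go} for a recent additive improvement of the upper
bound.

Much less is known over an infinite field of characteristic $p>0$. If
$p>n$, Higman's exponential bound still holds. Lopatin \cite{Lo}
conjectured that Razmyslov's bound holds as well, but we know of no
earlier polynomial bound that is independent of $d$ and covers all
$p>n$. If $p\le n$, both numbers grow at least linearly in $d$
\cite{DKZ}, and the problem is to find their growth in $n$. Zelmanov
asked whether the nilpotency index grows exponentially. Belov and
Kharitonov \cite{BK} obtained a subexponential bound, Derksen and Makam
\cite{DM1} proved that $\beta_K(n,d)\le(d+1)n^4$, and Domokos
\cite{Dom} deduced that $N_K(n,d)\le(d+2)n^4$. In the other direction,
the best bound in $n$ that we know of is Kuzmin's quadratic one, which
is valid in every characteristic \cite{Dom}.

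A related picture occurs for the queer Lie superalgebra. Benkart,
Guay, Jung, Kang and Wilcox \cite{BGJKW} describe its centralizers on
mixed tensor space by walled diagrams carrying {\it beads}. A bead is
odd, its square is $\pm1$, and it can be slid through a diagram; a
closed loop is zero whether or not it carries a bead. They then
transfer results from a special fibre by Nakayama's lemma. Similar
devices appear below, although none of their theorems is needed here.

Our aim is to determine the exponent of growth in positive
characteristic. We first treat $p>n$. Here the nil algebra is
controlled by walled diagrams with loops set equal to zero. Razmyslov's
argument rests on the vanishing of a quotient $\msA_m(n)$ of the group
algebra of the symmetric group $\Sigma_m$, and for $p<2n$ this quotient
does not vanish. We show that it contains a bead instead: an odd
element of square one that can be placed on any $n^2$ strands
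(Proposition \ref{prop:bead}). Since loops remain zero when the bead is
added, we obtain
$$
\beta_K(n,d)\le N_K(n,d)\le 2n^2\qquad\text{for all }p>n,
$$
and the bound $n^2$ for $p>2n$ (Theorem \ref{th:quadratic}). With
Kuzmin's bound, this shows that the nilpotency index has order $n^2$
wherever the Nagata--Higman theorem applies.

We then turn to small $p$, where the answer is different. Matrices with
nilpotent beads as entries give a cubic lower bound (Theorem
\ref{th:lower}), and Frobenius splitting gives an upper bound that
matches it up to a logarithm (Theorem \ref{th:upper}). For $n\ge4p$ the
outcome is
$$
\frac{d\,n^3}{72\,p^2}\ \le\ N_K(n,d),\ \beta_K(n,d)\ \le\
(d+1)\,n^3\,(2\log_2n+5).
$$
Thus the exponent of $n$ equals $3$ in each fixed positive
characteristic (Theorem \ref{th:cubic}). The same holds for the
generators of the ring of matrix invariants over $\Z$ (Corollary
\ref{cor:integral}).

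Three finer questions are not settled here. For $n<p<2n$ we prove
Lopatin's conjecture only up to a factor of $2$. We do not remove the
logarithm, and we do not determine the dependence on $p$ when $p\le n$.

\vskip3mm
\section{The nil algebra and walled diagrams}

We start by fixing notation. Let $\msF_d$ be the free associative
$K$-algebra without unit on $x_1,\dots,x_d$. Then $N_K(n,d)$ is the
least $N$ such that every word of length $N$ lies in the ideal of
$\msF_d$ generated by the powers $f^n$, $f\in\msF_d$. By inclusion and
exclusion, this ideal contains the ideal $\msI_n$ generated by the sums
$$
\sum_{\tau\in\Sigma_n}w_{\tau(1)}w_{\tau(2)}\cdots w_{\tau(n)},
$$
where $w_1,\dots,w_n$ are nonempty words.

For $K$ infinite, let $\msR_K=K[M_n^d]^{GL_n}$ be the graded ring of
invariants of $d$ matrices. Let $\msR_\Z$ be the ring of complex
invariants with integer coefficients, and define $\beta_\Z(n,d)$ in the
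same way as $\beta_K(n,d)$. A superscript $+$ denotes the ideal spanned
by the components of positive degree. The elements of $(\msR_K^+)^2$ are
called \emph{decomposable}, so $\beta_K(n,d)$ is the largest degree of a
homogeneous invariant that is not decomposable. Whenever $\msR_K$ or
$\beta_K$ appears, $K$ is understood to be infinite.

We will use the following known results. The first inequality in (ii)
rests on a theorem of Zubkov \cite{Zu}.

\begin{theorem}\label{th:known}\hfill
\begin{itemize}
\item[(i)] (Donkin \cite{Don}) The ring $\msR_\Z$ is generated by the
coefficients of the characteristic polynomials of the nonempty words in
the $d$ matrices, and $\msR_K=K\otimes_\Z\msR_\Z$.
\item[(ii)] (Domokos \cite{Dom}) If $K$ is infinite of positive
characteristic, then $N_K(n,d)\le\beta_K(n,d+1)$ and
$N_K(n,d)\ge n(n+1)/2$.
\end{itemize}
\end{theorem}

Let $\msV=K^n$, and identify the mixed tensor space
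$\msV^{\otimes m}\otimes(\msV^*)^{\otimes m}$ with $M_n^{\otimes m}$. A
permutation $\sigma\in\Sigma_m$ can be drawn as a walled diagram whose
$m$ strands join the copies of $\msV$ to the copies of $\msV^*$. Insert
matrices $x_1,\dots,x_{m-1}$ in the first $m-1$ pairs of factors and
leave the last pair open. The cycle of $\sigma$ through $m$ becomes an
open strand carrying a word, and each other cycle becomes a closed
loop. The next definition gives every loop the value zero.

\begin{definition}
Let $\msL_m\subseteq K\Sigma_m$ be the span of the permutations that
are not $m$-cycles. Define a linear map $\pi:K\Sigma_m\to\msF_{m-1}$ by
$\pi(\msL_m)=0$ and
$$
\pi(\sigma)=x_{\sigma(m)}x_{\sigma^2(m)}\cdots x_{\sigma^{m-1}(m)}
\qquad\text{if $\sigma$ is an $m$-cycle.}
$$
For $m>n$, let $\msJ_m(n)$ be the two-sided ideal of $K\Sigma_m$
generated by
$$
\sum_{\rho\in\Sigma_{n+1}}\rho\qquad\text{and}\qquad
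\sum_{\rho\in\Sigma_{n+1}}\sgn(\rho)\rho,
$$
and put $\msA_m(n)=K\Sigma_m/\msJ_m(n)$.
\end{definition}

The automorphism $\sigma\mapsto\sgn(\sigma)\sigma$ preserves
$\msJ_m(n)$. Hence $\msA_m(n)$ is a superalgebra, graded by the parity
of permutations. The following observation goes back to Razmyslov
\cite{Ra}.

\begin{lemma}\label{lem:loops}
We have $\pi(\msJ_m(n))\subseteq\msI_n$. Consequently, if $\msL_m$ maps
onto $\msA_m(n)$, then $x_1x_2\cdots x_{m-1}\in\msI_n$.
\end{lemma}

\begin{proof}
The ideal $\msJ_m(n)$ is spanned by the elements
$\sum_{\rho\in\Sigma_B}\rho\sigma$ and
$\sum_{\rho\in\Sigma_B}\sgn(\rho)\rho\sigma$, where $\sigma\in\Sigma_m$
and $\Sigma_B$ is the symmetric group of a subset $B$ of size $n+1$.
All $m$-cycles have the same sign, so these two elements have the same
image under $\pi$ up to sign. If the coset $\Sigma_B\sigma$ contains no
$m$-cycle, the image is zero. Otherwise we may assume that $\sigma$ is
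an $m$-cycle.

Cut the cyclic word of $\sigma$ just before each letter of $B$. This
gives $n+1$ nonempty arcs. Write the arc containing $x_m$ as $vx_mu$,
and call the others $w_1,\dots,w_n$. The elements of $\Sigma_B\sigma$
are all the ways of joining the ends of the arcs to their beginnings,
and the $m$-cycles among them correspond to the cyclic orders of the
arcs. The image is therefore
$\sum_{\tau}u\,w_{\tau(1)}\cdots w_{\tau(n)}\,v\in\msI_n$.

If $\msL_m+\msJ_m(n)=K\Sigma_m$, the whole image of $\pi$ lies in
$\msI_n$, which gives the last assertion.
\end{proof}

\vskip3mm
\section{The simple modules of $\msA_m(n)$}

In this section and the next, $K$ is any field of characteristic $p>n$.
In particular $p$ is odd, and we write $p=2h+1$.

We follow the conventions of \cite{Ja}. Thus $S^\lambda$ is a Specht
module, and the simple $K\Sigma_m$-modules are the heads $D^\lambda$ of
the $S^\lambda$ with $\lambda$ $p$-regular. We write $|\lambda|$ for the
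size of $\lambda$ and $\ell(\lambda)$ for its number of rows. A
partition with at most $n$ rows is $p$-regular. Define $\lambda^*$ by
$D^{\lambda^*}\cong D^\lambda\otimes\sgn$.

\begin{definition}
A $p$-regular partition $\lambda$ is \emph{admissible} if
$\ell(\lambda)\le n$ and $\ell(\lambda^*)\le n$.
\end{definition}

\begin{lemma}\label{lem:admissible}
If $D^\lambda$ is an $\msA_m(n)$-module, then $\lambda$ is admissible.
\end{lemma}

\begin{proof}
Let $\kappa_T$ be the column antisymmetrizer of a $\lambda$-tableau $T$,
and let $e_T$ be the corresponding generator of $S^\lambda$. Then
$\kappa_Tv=\langle v,e_T\rangle e_T$ for $v\in S^\lambda$. Since $e_T$
is not in the radical of the form, $\kappa_TD^\lambda\ne0$. If
$\ell(\lambda)>n$, then $\kappa_T\in\msJ_m(n)$, a contradiction. The
same argument applies to $D^\lambda\otimes\sgn$, which is also an
$\msA_m(n)$-module.
\end{proof}

We recall Mullineux's description of $\lambda^*$. Read the rim of
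$\lambda$ from the top right to the bottom left. Its first $p$ boxes, or
all of them if there are fewer, form the first \emph{segment}. If a
segment ends in a row other than the last, the next segment starts at
the right end of the following row and is formed in the same way. The
union of the segments is the \emph{$p$-rim}. It contains at least one
box of every row. If its size is not divisible by $p$, then it contains
the whole last row.

Put $\lambda^{(1)}=\lambda$, and obtain $\lambda^{(j+1)}$ by removing
the $p$-rim of $\lambda^{(j)}$. For each \emph{stage} $j$ with
$\lambda^{(j)}\neq\emptyset$, let $a_j$ be the size of that $p$-rim, and
put $r_j=\ell(\lambda^{(j)})$. Then $|\lambda|=\sum_ja_j$. Write
$a_j^*$ and $r_j^*$ for the corresponding numbers of $\lambda^*$.

\begin{theorem}{\rm(\cite{Mu,FK})}\label{th:mullineux}
The partitions $\lambda$ and $\lambda^*$ have the same number of stages,
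$a_j^*=a_j$, and
$$
r_j+r_j^*=\begin{cases}a_j&\text{if $p$ divides $a_j$,}\\
a_j+1&\text{otherwise.}\end{cases}
$$
\end{theorem}

If $\lambda$ is admissible, then $a_j\le2n<2p$. So each stage is of one
of two kinds:
\begin{itemize}
\item[(a)] $a_j=p=r_j+r_j^*$;
\item[(b)] $a_j\ne p$, \ $a_j=r_j+r_j^*-1$, and both partitions lose
their last row.
\end{itemize}
The sequences $r_j$ and $r_j^*$ are weakly decreasing.

\begin{lemma}\label{lem:small}
Let $\lambda$ be admissible with no stage of kind (a). Then
$|\lambda|\le n^2$, and the inequality is strict if $p<2n$.
\end{lemma}

\begin{proof}
We have $r_j,r_j^*\le n-j+1$, so $a_j\le2(n-j)+1$ and there are at most
$n$ stages. Summing gives $|\lambda|\le n^2$. In case of equality, every
odd number between $1$ and $2n-1$ is one of the $a_j$. If $p<2n$, then
$p$ is such a number, contrary to the hypothesis.
\end{proof}

\begin{corollary}\label{cor:vanish}
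If $p>2n$ and $m>n^2$, then $\msA_m(n)=0$.
\end{corollary}

\begin{proof}
Stages of kind (a) cannot occur when $p>2n$. By Lemmas
\ref{lem:admissible} and \ref{lem:small}, $\msA_m(n)$ has no simple
modules.
\end{proof}

For the rest of the section, assume that $n<p<2n$, and put $t=n-h\ge1$.

\begin{example}
Let $\lambda$ be the rectangle with $h$ rows of length at least $h+2$.
Then $a_1=p$ and $r_1^*=h+1\le n$. So there are admissible partitions of
arbitrarily large size, and the proof of Corollary \ref{cor:vanish}
breaks down. These $D^\lambda$ are among Kleshchev's completely
splittable modules \cite{Kl}.
\end{example}

We will divide the large admissible partitions into two classes that
are exchanged by the sign and preserved by restriction.

\begin{definition}
A partition $\lambda$ is \emph{thin} if $\ell(\lambda)\le n$ and
$\lambda_{h+1}\le t-1$.
\end{definition}

\begin{proposition}\label{prop:dichotomy}
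If $\lambda$ is admissible and $|\lambda|\ge n^2$, then exactly one of
$\lambda$ and $\lambda^*$ is thin.
\end{proposition}

\begin{proof}
For a partition $\nu$ whose rim has at least $p$ boxes, let $i(\nu)$ be
the row in which the first segment ends. The rim boxes have contents
$\nu_1-1,\nu_1-2,\dots$, and the rightmost box of row $j$ has content
$\nu_j-j$. Hence
$$
i(\nu)=\max\{\,j\le\ell(\nu)\mid \nu_j-j\ge\nu_1-p\,\}.
$$
Let $\mu$ be obtained from $\nu$ by removing the $p$-rim, and suppose
that the rim of $\mu$ also has at least $p$ boxes. We claim that
\begin{equation}\label{eq:monotone}
i(\mu)\ge i(\nu).
\end{equation}
Put $i=i(\nu)$. The last box removed from row $i$ has content
$\nu_1-p$, and $\mu_1\le\nu_1-1$. Therefore
$$
\mu_i-i=\nu_1-p-1\ge\mu_1-p\ge1-\ell(\mu),
$$
where the last inequality is the hypothesis on the rim of $\mu$. This
forces $i\le\ell(\mu)$, and \eqref{eq:monotone} follows.

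We now show that at least one of $\lambda$ and $\lambda^*$ is thin. By
Lemma \ref{lem:small} there is a stage of kind (a); let $z$ be the first
one. Since $r_z+r_z^*=2h+1$, we may assume that $r_z\le h$, after
exchanging $\lambda$ and $\lambda^*$ if necessary. If $z=1$, then
$\lambda_{h+1}=0$ and $\lambda$ is thin.

Suppose that $z>1$. Each $\lambda^{(j)}$ with $j\le z$ contains
$\lambda^{(z)}$, so its rim has at least $p$ boxes. By
\eqref{eq:monotone},
$$
i:=i(\lambda)\le i(\lambda^{(z)})=r_z\le h .
$$
Moreover $p<a_1<2p$. So the $p$-rim of $\lambda$ has two segments, and
the second is the entire rim of the rows below row $i$. Counting its
boxes gives
$$
\lambda_{i+1}+(r_1-i)-1=a_1-p=r_1+r_1^*-1-p .
$$
Thus $\lambda_{h+1}\le\lambda_{i+1}=r_1^*+i-p\le n+h-p=t-1$, and
$\lambda$ is thin.

Finally, suppose that both partitions are thin. The stages with
$\max(r_j,r_j^*)>h$ are the first $u$ stages, for some $u\ge0$. One of
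the two partitions loses a box from row $h+1$ at each of these stages,
so $u\le t-1$. We claim that $a_j\le2(n-j)+1$ for $j\le u$. If the
stages $1,\dots,j$ are all of kind (b), this follows as in Lemma
\ref{lem:small}. Otherwise $a_j\le r_j+r_j^*\le p=2(n-t)+1$, and the
claim again holds.

After stage $u$ both partitions have at most $h$ rows. All later stages
are therefore of kind (b), and together they remove at most $h^2$
boxes. Since $n-u\ge h+1$,
$$
|\lambda|\le n^2-(n-u)^2+h^2<n^2,
$$
contrary to the hypothesis.
\end{proof}

To deal with restriction we use the Jantzen--Schaper formula; see
\cite{JM} or \cite[Chap.~5]{Ma}. For a partition $\lambda$ with at most
$n$ rows, put $\gamma_j=\lambda_j+n-j$ for $1\le j\le n$, and let
$H_{ja}$ be the hook length of the box in row $j$ and column $a$. Let
$v_p$ be the $p$-adic valuation.

\begin{theorem}{\rm(Jantzen--Schaper)}\label{th:schaper}
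Every composition factor of the radical of $S^\lambda$ occurs with
nonzero multiplicity in the virtual module
$$
\sum_{1\le j<l\le n}\ \sum_{a=1}^{\lambda_l}
\bigl(v_p(H_{ja})-v_p(H_{la})\bigr)\,
S(\gamma_1,\dots,\gamma_j+H_{la},\dots,\gamma_l-H_{la},\dots,\gamma_n).
$$
Here $S(\delta_1,\dots,\delta_n)$ is zero if two entries coincide.
Otherwise it is $[S^\rho]$ times the sign of the permutation that sorts
the entries into decreasing order, where the sorted entries are the
numbers $\rho_j+n-j$.
\end{theorem}

\begin{proposition}\label{prop:restriction}
Let $\lambda$ be thin and $k\le|\lambda|$. Every composition factor of
the restriction of $D^\lambda$ to $\Sigma_k$ has the form $D^\mu$ with
$\mu$ thin.
\end{proposition}

\begin{proof}
We first prove that all composition factors of $S^\lambda$ are labelled
by thin partitions, by downward induction in the dominance order. Since
$\gamma_{h+1}=\lambda_{h+1}+t-1$, a partition with at most $n$ rows is
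thin if and only if at most $h$ of the numbers $\gamma_j$ exceed $2t-2$.
Note that
$$
2t-2=2n-p-1<p .
$$

Consider a nonzero term $\pm[S^\rho]$ in Theorem \ref{th:schaper} whose
coefficient is not zero. One of $H_{ja}$ and $H_{la}$ is divisible by
$p$, and $\gamma_j\ge H_{ja}>H_{la}$. Hence $\gamma_j\ge p>2t-2$. The
only entry that increases was thus already greater than $2t-2$, so the
number of such entries does not go up, and $\rho$ is thin. As $\rho$
strictly dominates $\lambda$, the induction hypothesis applies to
$S^\rho$. This accounts for the radical of $S^\lambda$, and the
remaining factor is $D^\lambda$.

By the branching rule, each composition factor of the restriction of
$D^\lambda$ to $\Sigma_k$ is a composition factor of some $S^\nu$ with
$\nu\subseteq\lambda$. Such a partition $\nu$ is thin, so the
proposition follows.
\end{proof}

\vskip3mm
\section{The sliding bead and the quadratic bound}

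We can now construct the odd element that replaces the vanishing of
$\msA_m(n)$.

\begin{proposition}\label{prop:bead}
Assume that $n<p<2n$, and put $k=n^2$ and $m=2k+1$. There is an element
$\mathbf c\in\msA_m(n)$ with the following properties.
\begin{itemize}
\item[(i)] $\mathbf c^2=1$.
\item[(ii)] For every subset $B\subset\{1,\dots,m\}$ of size $k$, the
element $\mathbf c$ is the image of a linear combination of odd
permutations in $\Sigma_B$.
\end{itemize}
\end{proposition}

\begin{proof}
Idempotents lift modulo the radical. So there is an idempotent
$e\in K\Sigma_k$ that acts as $1$ on $D^\mu$ for thin $\mu$ and as $0$
on the other simple modules. Let $e^*$ be its image under
$\sigma\mapsto\sgn(\sigma)\sigma$. Then $e^*$ acts on $D^\mu$ as $1$ if
$\mu^*$ is thin, and as $0$ otherwise. For a subset $B$ of size $k$,
identify $B$ with $\{1,\dots,k\}$ and let $e_B,e_B^*\in K\Sigma_B$ be
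the resulting idempotents.

Let $D^\lambda$ be a simple $\msA_m(n)$-module. The composition factors
$D^\mu$ of its restriction to $\Sigma_B$ are $\msA_k(n)$-modules. So
$\lambda$ and all these $\mu$ are admissible, and Proposition
\ref{prop:dichotomy} applies to them. If $\lambda$ is thin, then each
$\mu$ is thin by Proposition \ref{prop:restriction}, and no $\mu^*$ is
thin. An idempotent that acts as zero on all composition factors of a
module acts as zero on the module. Applying this to $1-e_B$ and $e_B^*$,
we find that $e_B=1$ and $e_B^*=0$ on $D^\lambda$. If $\lambda$ is not
thin, then $\lambda^*$ is thin, and twisting by the sign gives $e_B=0$
and $e_B^*=1$ on $D^\lambda$.

Two commuting idempotents of a finite-dimensional algebra are equal if
they agree on all simple modules. When $B$ and $B'$ are disjoint,
$K\Sigma_B$ commutes with $K\Sigma_{B'}$. Hence
\begin{equation}\label{eq:slide}
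e_B=e_{B'}\qquad\text{and}\qquad e_B^*=1-e_{B'}\qquad\text{in }\msA_m(n).
\end{equation}
If two subsets of size $k$ differ in a single element, then the
complement of their union has size $k$ and is disjoint from both. It
follows from \eqref{eq:slide} that the image $\bar e$ of $e_B$ is
independent of $B$, and that the image of $e_B^*$ is $1-\bar e$.

Put $\mathbf c=2\bar e-1$. Then $\mathbf c^2=1$. For each $B$, the
element $\mathbf c$ is the image of $e_B-e_B^*$, in which the even
permutations cancel.
\end{proof}

\begin{theorem}\label{th:quadratic}
Let $K$ be a field of characteristic $p>n$. Then
$x_1x_2\cdots x_{2n^2}\in\msI_n$, and $x_1x_2\cdots x_{n^2}\in\msI_n$ if
$p>2n$. Consequently, for every $d$,
$$
\beta_K(n,d)\le N_K(n,d)\le
\begin{cases}2n^2&\text{if }n<p<2n,\\ n^2&\text{if }p>2n.\end{cases}
$$
\end{theorem}

\begin{proof}
If $p>2n$, apply Lemma \ref{lem:loops} with $m=n^2+1$, using Corollary
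\ref{cor:vanish}.

Suppose that $p<2n$. Let $k$, $m$ and $\mathbf c$ be as in Proposition
\ref{prop:bead}, and let $\overline{\msL}$ be the image of $\msL_m$ in
$\msA_m(n)$. We claim that
\begin{equation}\label{eq:beadloop}
\mathbf c\,\overline{\msL}\subseteq\overline{\msL}.
\end{equation}
If $\sigma$ is not an $m$-cycle, it stabilizes a nonempty proper subset
$X$ of $\{1,\dots,m\}$. Replacing $X$ by its complement if necessary, we
may assume that $|X|>k$. Represent $\mathbf c$ on a subset $B$ of $X$.
Then $\mathbf c\sigma$ is a combination of permutations that stabilize
$X$, and none of these is an $m$-cycle. This proves
\eqref{eq:beadloop}.

Now let $\sigma$ be an $m$-cycle. Since $\mathbf c$ is odd,
$\mathbf c\sigma$ is a combination of permutations whose sign is
opposite to that of the $m$-cycles. So
$\mathbf c\sigma\in\overline{\msL}$, and
$$
\sigma=\mathbf c\,(\mathbf c\sigma)\in\overline{\msL}
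$$
by \eqref{eq:beadloop}. Thus $\overline{\msL}=\msA_m(n)$, and Lemma
\ref{lem:loops} gives $x_1\cdots x_{2n^2}\in\msI_n$.

The bounds for $N_K(n,d)$ follow by substituting generators for the
$x_i$. The comparison with $\beta_K$ is the classical one \cite{Pr}. As
$p>n$, Theorem \ref{th:known}\,(i) and Newton's formulas show that
$\msR_K$ is generated by traces of words. A word of length greater than
$N_K(n,d)$ is a combination of elements $uf^nv$, where $f\in\msF_d$,
$u$ and $v$ are words, and $v$ is nonempty. By the Cayley--Hamilton
theorem for $f$, the trace of such an element is decomposable.
\end{proof}

As in \cite{BGJKW}, a statement about the fibres gives one over the base
ring.

\begin{corollary}\label{cor:rings}
In an associative $\Z[1/n!]$-algebra with the identity $x^n=0$, every
product of $2n^2$ elements is zero.
\end{corollary}

\begin{proof}
Define $\msF_{2n^2}$ and $\msI_n$ over $\Z[1/n!]$, and let $M$ be the
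component of $\msF_{2n^2}/\msI_n$ that has degree one in each generator.
It is a finitely generated $\Z[1/n!]$-module. By Theorem
\ref{th:quadratic}, $M/pM=0$ for each prime $p>n$. Nakayama's lemma shows
that $M$ vanishes at every maximal ideal, so $M=0$.
\end{proof}

\begin{remark}
The factor $2$ arises because the bead needs $n^2$ strands on one side
of a loop. Higman's proof \cite{Hi} has a similar doubling, but it
occurs at each step of an induction on $n$. Here it occurs only once.
\end{remark}

\vskip3mm
\section{The nilpotent beads and the cubic lower bound}

In this section $p$ is any prime with $2p\le n$. Put
$$
s=\lfloor n/2p\rfloor\qquad\text{and}\qquad L=(d-1)(p-1)s^2(s+1).
$$
The standard example showing that the Nagata--Higman theorem fails for
$p\le n$ is a truncated polynomial algebra. We use its generators as
beads, placing $s^2$ of them in each of $d-1$ matrices. The matrices are
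arranged so that a word needs about $s$ letters to collect each bead.

\begin{definition}
Let $\msC$ be the commutative ring generated over $\Z$ by elements
$\xi_{aji}$, for $1\le a\le d-1$ and $1\le i,j\le s$, subject to
$\xi_{aji}^p=0$. Let $\mfm$ be the ideal generated by the $\xi_{aji}$,
and put $\omega=\prod_{a,j,i}\xi_{aji}^{p-1}$. Define
$x,y_1,\dots,y_{d-1}\in M_{2s}(\msC)$ by their right action on an
ordered basis $e_1,\dots,e_s,f_1,\dots,f_s$ of row vectors:
$$
e_ix=e_{i+1},\qquad f_jx=f_{j+1},\qquad e_iy_a=\delta_{is}f_1,\qquad
f_jy_a=\sum_{i=1}^s\xi_{aji}\,e_i .
$$
Basis vectors with index greater than $s$ are understood to be zero.
\end{definition}

The ring $\msC$ is free over $\Z$, and $\omega$ belongs to its monomial
basis. Modulo $\mfm$, the $d$ matrices are strictly upper triangular.
Also $c^p\in p\msC[T]$ for each $c\in\mfm[T]$, because the $p$-th power
map is additive modulo $p$ and kills each nonconstant monomial in the
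$\xi_{aji}$.

Consider the words
$$
w_{aji}=y_a\,x^{j-1}\,y_a\,x^{s-i}.
$$
From the definition,
\begin{equation}\label{eq:action}
e_l\,w_{aji}=\delta_{ls}\sum_{b=1}^{i}\xi_{ajb}\,e_{b+s-i},\qquad
f_l\,w_{aji}=\xi_{a,l,s-j+1}\,f_{s-i+1}.
\end{equation}

\begin{lemma}\label{lem:word}
Let $W$ be a product of the words $w_{aji}$ in which each of them occurs
$p-1$ times.
\begin{itemize}
\item[(i)] The length of $W$ is $L$, and the coefficient of $e_s$ in
$e_sW$ is $\omega$.
\item[(ii)] If $s\ge2$, the factors can be ordered so that
$\tr W=\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The length of $w_{aji}$ is $s+1+j-i$, and summing over all factors
gives $L$. By \eqref{eq:action}, each $w_{aji}$ preserves the span of
the $e_l$ and kills $e_l$ for $l\ne s$. The coefficient of $e_s$ in
$e_sw_{aji}$ is $\xi_{aji}$. These coefficients therefore multiply, and
their product is $\omega$.

(ii) Order the factors so that $W$ begins with
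$w_{1,2,1}\,(w_{1,1,1})^{p-1}\,w_{1,1,2}$. By \eqref{eq:action}, the first
factor sends every $f_l$ to a multiple of $f_s$. Each of the next $p$
factors is applied to $f_s$ and contributes $\xi_{1,s,s}$. Hence
$f_lW=0$ for all $l$. Also $e_lW=0$ for $l\ne s$, so $\tr W=\omega$ by
(i).
\end{proof}

\begin{theorem}\label{th:lower}
Let $K$ be a field of characteristic $p$, with $2p\le n$. Then
$N_K(n,d)>L$. If $n\ge4p$, then also $\beta_K(n,d)\ge L$.
\end{theorem}

\begin{proof}
Let $\mathsf E$ be the subalgebra without unit of
$M_{2s}(K\otimes_\Z\msC)$ generated by $x,y_1,\dots,y_{d-1}$. An element
$g\in\mathsf E$ is strictly upper triangular modulo $\mfm$. By the
Cayley--Hamilton theorem,
$$
g^{2s}=c_0+c_1g+\dots+c_{2s-1}g^{2s-1}\qquad\text{with }
c_l\in K\otimes_\Z\mfm .
$$
The terms on the right commute and $c_l^p=0$, so $g^{2sp}=0$. Since
$2sp\le n$, the algebra $\mathsf E$ satisfies the identity $g^n=0$. It
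has $d$ generators, and $W\ne0$ in $\mathsf E$ by Lemma
\ref{lem:word}\,(i). Thus $N_K(n,d)>L$.

Now let $n\ge4p$, so that $s\ge2$, and choose $W$ as in Lemma
\ref{lem:word}\,(ii). Replace each of the $d$ matrices by the block
diagonal sum of $p$ copies of it and a zero block of size $n-2sp$.
Evaluation at this tuple is a ring homomorphism
$\phi:\msR_\Z\to\msC$. For a nonempty word $u$, the determinant of the
$2s\times2s$ matrix $1+Tu$ has the form $1+c$ with $c\in\mfm[T]$. The
corresponding $n\times n$ determinant is $(1+c)^p\in1+p\msC[T]$. By
Theorem \ref{th:known}\,(i),
$$
\phi(\msR_\Z^+)\subseteq p\msC .
$$

Let $F\in\msR_\Z$ be the trace of the word $W$ in $d$ generic
$n\times n$ matrices; it has degree $L$. Suppose that $F$ is
decomposable in $\msR_K=K\otimes_\Z\msR_\Z$. Then
$F\in(\msR_\Z^+)^2+p\msR_\Z^+$, and so $\phi(F)\in p^2\msC$. But
$\phi(F)=p\omega$, a contradiction. Hence $\beta_K(n,d)\ge L$.
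\end{proof}

\begin{example}
Taking $K=\F_2$ and $d=2$ gives a ring with two generators and the
identity $x^n=0$ in which some product of more than
$\lfloor n/4\rfloor^3$ elements is nonzero.
\end{example}

\vskip3mm
\section{The cubic upper bound and the exponent of growth}

In this section $K$ is infinite of characteristic $p>0$. By Theorem
\ref{th:known}\,(i), $\beta_K(n,d)$ depends only on $p$, so in bounding
it we may assume that $K$ is algebraically closed. We write
$\msR=\msR_K$ and put
$$
b=2n\log_2n+5n .
$$
We need two further results.

\begin{theorem}\label{th:inputs}\hfill
\begin{itemize}
\item[(i)] (Shitov \cite{Sh}) The algebra generated by a set of
$k\times k$ matrices over a field is spanned by the words of length at
most $2k\log_2k+4k$ in these matrices.
\item[(ii)] (Hashimoto \cite{Ha}) The ring $\msR$ is strongly
$F$-regular. In particular, the inclusion $\msR^p\subseteq\msR$ splits
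as a map of $\msR^p$-modules.
\end{itemize}
\end{theorem}

Hashimoto's theorem concerns the invariants of a connected reductive
group in a symmetric algebra with a good filtration, and $K[M_n^d]$ has
such a filtration by \cite{Don}. Derksen and Makam used Hashimoto's
work for their degree bound in \cite{DM1}, and they used (i) for
separating invariants in \cite{DM2}. The next lemma follows the method
of \cite{DM2}, with attention to multiplicities divisible by $p$.

\begin{lemma}\label{lem:nullcone}
Let $\mfa$ be the ideal of $\msR$ generated by the homogeneous elements
of positive degree at most $b$. Then the radical of $\mfa$ is $\msR^+$.
\end{lemma}

\begin{proof}
Every maximal ideal of $\msR$ is given by evaluation at a $d$-tuple of
matrices. Invariants take the same values on a tuple and on its
semisimplification. So it suffices to show that a semisimple tuple on
which $\mfa$ vanishes is zero.

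Suppose not. Write the representation as $\bigoplus_iV_i^{\oplus m_i}$
plus a summand on which all $d$ matrices vanish. Here the $V_i$ are
pairwise nonisomorphic simple modules, on each of which some matrix acts
nontrivially. Let $q$ be the largest power of $p$ dividing all the
$m_i$, and put $k=\sum_i\dim V_i$, so that $qk\le n$. Define a nonzero
linear form on $\prod_i\End_K(V_i)$ by
$$
\tau=\sum_i\frac{m_i}{q}\,\tr_{V_i}.
$$
For a nonempty word $w$,
$$
\det(1+Tw)=\Bigl(\prod_i\det\nolimits_{V_i}(1+Tw)^{m_i/q}\Bigr)^{q},
$$
and the coefficient of $T^q$ is $\tau(w)^q$. This coefficient is the
value of an invariant whose degree is $q$ times the length of $w$. Hence
$\tau$ vanishes on all nonempty words of length at most $b/q$.

By the density theorem, the unital algebra generated by the $d$ matrices
on $\bigoplus_iV_i$ is $\prod_i\End_K(V_i)$. The nonempty words span an
ideal that projects nontrivially to each factor, so they span the whole
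algebra. Applying Theorem \ref{th:inputs}\,(i) to the part of a word
after its first letter, we see that nonempty words of length at most
$2k\log_2k+4k+1$ suffice. This number is at most $b/q$. So $\tau=0$, a
contradiction.
\end{proof}

The passage from Lemma \ref{lem:nullcone} to a degree bound follows the
proof of the Brian\c{c}on--Skoda theorem by Hochster and Huneke
\cite{HH}. It avoids the choice of a homogeneous system of parameters.

\begin{theorem}\label{th:upper}
For every infinite field $K$ of positive characteristic,
$$
\beta_K(n,d)\le d\,n^3(2\log_2n+5)\qquad\text{and}\qquad
N_K(n,d)\le(d+1)\,n^3(2\log_2n+5).
$$
\end{theorem}

\begin{proof}
Put $\delta=dn^2$, so that $\dim\msR\le\delta$. Choose homogeneous
generators $g_1,\dots,g_r$ of $\mfa$ of positive degree at most $b$. By
Lemma \ref{lem:nullcone} and the graded form of Nakayama's lemma, $\msR$
is a finitely generated module over $K[g_1,\dots,g_r]$. Let $E$ bound
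the degrees of a set of homogeneous module generators. Then a
homogeneous element of degree $D$ lies in $\mfa^l$ whenever
$lb\le D-E$.

Let $\mathcal O$ be the localization of $\msR$ at $\msR^+$. Its residue
field is infinite, so $\mfa\mathcal O$ has a reduction with $\delta$
generators \cite{NR}. That is, there are an ideal
$\mfb=(z_1,\dots,z_\delta)\subseteq\mfa\mathcal O$ and an integer $c$
such that $\mfa^{l+c}\mathcal O\subseteq\mfb^{\,l}$ for all $l$.

Let $f\in\msR$ be homogeneous of degree $D>\delta b$. For a sufficiently
large power $q$ of $p$ we have $(\delta q+c)b\le qD-E$. Therefore
$$
f^q\in\mfa^{\delta q+c}\mathcal O\subseteq\mfb^{\,\delta q}
\subseteq(z_1^q,\dots,z_\delta^q).
$$
By Theorem \ref{th:inputs}\,(ii), there is an $\mathcal O^q$-linear
projection of $\mathcal O$ onto $\mathcal O^q$. Applying it gives
$f^q=\sum_iu_i^qz_i^q$ with $u_i\in\mathcal O$. As $\mathcal O$ is a
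domain, $f=\sum_iu_iz_i\in\mfa\mathcal O$. The ideal $\mfa$ is
$\msR^+$-primary, so $f\in\mfa$. Since $D>b$, it follows that $f$ is
decomposable.

Thus $\beta_K(n,d)\le\delta b$, which is the first inequality. The
second follows from Theorem \ref{th:known}\,(ii).
\end{proof}

Combining the two bounds, we obtain the main result for small
characteristic.

\begin{theorem}\label{th:cubic}
Let $K$ be an infinite field of characteristic $p>0$. For $d\ge2$ and
$n\ge4p$, both $N_K(n,d)$ and $\beta_K(n,d)$ lie between
$$
\frac{d\,n^3}{72\,p^2}\qquad\text{and}\qquad(d+1)\,n^3(2\log_2n+5).
$$
In particular, for fixed $p$ both are equal to $d\,n^{3+o(1)}$ as
$n\to\infty$, uniformly in $d$.
\end{theorem}

\begin{proof}
The upper bound is Theorem \ref{th:upper}. With
$s=\lfloor n/2p\rfloor\ge2$ we have $s+1>n/2p$ and
$s\ge\frac23(s+1)>n/3p$. Also $(d-1)(p-1)\ge dp/4$. Hence
$L\ge dn^3/(72p^2)$, and Theorem \ref{th:lower} gives the lower bound.
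\end{proof}

\begin{corollary}\label{cor:integral}
For $n\ge8$ and $d\ge2$,
$$
(d-1)\lfloor n/4\rfloor^3\le\beta_\Z(n,d)\le d\,n^3(2\log_2n+5).
$$
\end{corollary}

\begin{proof}
Each homogeneous component of $\msR_\Z^+/(\msR_\Z^+)^2$ is a finitely
generated abelian group. By Nakayama's lemma, it is zero if and only if
it is zero modulo every prime. By Theorem \ref{th:known}\,(i),
$\beta_\Z(n,d)$ is therefore the maximum of
$\beta_{\overline{\F}_p}(n,d)$ over all primes $p$. Now apply Theorem
\ref{th:upper}, and Theorem \ref{th:lower} with $p=2$.
\end{proof}

\begin{remark}
The logarithm enters only through Theorem \ref{th:inputs}\,(i). Any
bound linear in $k$ in its place, such as the bound $2k-2$ conjectured
by Paz (see \cite{Sh}), shows by the same proof that $N_K(n,d)$ and
$\beta_K(n,d)$ have order exactly $dn^3$ for fixed $p$.
\end{remark}

\begin{remark}
The bounds for $N_K(n,d)$ in Theorems \ref{th:quadratic} and
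\ref{th:lower} hold over finite fields as well. The bound in Theorem
\ref{th:upper} depends on Theorem \ref{th:known}\,(ii), and we have not
proved it for finite fields.
\end{remark}

\end{document}
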